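\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,bm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\DeclareMathOperator{\ddeg}{ddeg}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rv}{rv}
\DeclareMathOperator{\res}{res}
\newcommand{\RV}{\mathrm{RV}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\oo}{\mathfrak o}
\newcommand{\kk}{\bm k}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\x}{\times}
\newcommand{\pconv}{\rightsquigarrow}
\newcommand{\prece}{\preccurlyeq}
\newcommand{\ges}{\geqslant}
\newcommand{\les}{\leqslant}
\newcommand{\Hahn}[1]{\kk(\!(t^{#1})\!)}
\newcommand{\Tcl}{T^{\mathrm{cl}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
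\newtheorem*{defn}{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\title{On the model theory of valued differential fields with small derivation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the existentially closed valued differential fields with small derivation.
They do not form an elementary class, so there is no model companion.
Nevertheless they all have the same theory, which is decidable, has NIP, and eliminates quantifiers once one binary relation is added to the language.
This follows from an Ax--Kochen--Ershov theorem for a class of differential-henselian fields that includes the monotone ones and contains an extension of every valued differential field with small derivation.
We also prove a differential version of Kaplansky's structure theorem, in which the derivation of the Hahn field commutes with infinite sums.
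\end{abstract}

\maketitle

\section{Introduction}

This paper studies the elementary theories of valued differential fields whose derivation need not be monotone.
We start with the setting, in the terminology of \cite{ADH} and \cite{DPC}.
By $K$ we always denote a field with a derivation $\partial$ and a surjective valuation $v\colon K^\x\to\Gamma$ whose residue field $\kk=\cO/\oo$ has characteristic $0$.
We put $a'=\partial a$, and $a^\dagger=a'/a$ if $a\neq0$.
The relations $a\prece b$, $a\prec b$, $a\asymp b$, $a\sim b$ stand for $va\ges vb$, $va>vb$, $va=vb$, $a-b\prec b$.
The corresponding objects for another such field $L$ are $\Gamma_L$, $\kk_L$, and so on.

All valued differential fields below, extensions included, are required to have \emph{small derivation}: $\partial\oo\subseteq\oo$.
This just normalizes continuity, as a derivation is continuous exactly when some nonzero multiple of it is small \cite[Lemma~4.4.7]{ADH}.
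It implies $\partial\cO\subseteq\cO$, which makes $\kk$ a differential field.
One calls $K$ \emph{monotone} if $g^\dagger\prece1$ for all $g\in K^\x$.
In general we only have
\begin{equation}\label{eq:small}
g^\dagger\succ1\ \Longrightarrow\ v(g^\dagger)=o(vg),
\end{equation}
where $\alpha=o(\gamma)$ means that $n|\alpha|<|\gamma|$ for all $n\ges1$.
The field $\kk$ is \emph{linearly surjective} if every nonzero linear differential operator over $\kk$ maps $\kk$ onto itself.
We say that $K$ is \emph{differential-henselian} (\emph{d-henselian}) if $\kk$ is linearly surjective and every $P\in\cO\{Y\}$ whose reduction has constant term $0$ and nonzero linear part has a zero in $\oo$.

The uniqueness theorems of van den Dries and Pynn-Coates \cite{DPC} are part of a program to do for these fields what Kaplansky \cite{Kap}, Robinson \cite{Rob}, and Ax, Kochen, and Ershov \cite{AK,Er} did for valued fields.
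The aim is to describe the maximal ones, the existentially closed ones, and the elementary theories of the henselian ones.
In the monotone case this has been achieved: Scanlon \cite{Sc} found a model completion, and an Ax--Kochen--Ershov (AKE) theorem for fields with many constants, which Hakobyan \cite{Ha} extended to all monotone d-henselian fields.
Pynn-Coates \cite{PC2} obtained a model completion and an AKE theorem for certain pre-$H$-fields, which are ordered and have no nonzero infinitesimal constants.
We know of no such results that allow both a small constant $\varepsilon$ and an exponential like $e^{x/\varepsilon}$.

Our first theorem needs no assumption beyond small derivation.
Here \emph{existentially closed} refers to the class of all valued differential fields with small derivation.

\begin{thm}\label{thm:ec}
$K$ is existentially closed if and only if:
\begin{enumerate}
\item $K$ is algebraically closed and d-henselian, and $\kk$ is differentially closed;
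\item the nonzero archimedean classes of $\Gamma$ form a nonempty dense order without endpoints;
\item for all $\gamma>0$ in $\Gamma$ and all $a\in K$ with $a\prece1$ or $va=o(\gamma)$, there is $g\in K^\x$ with $g^\dagger=a$ and $|vg|\les\gamma$.
\end{enumerate}
These fields do not form an elementary class, so the theory of valued differential fields with small derivation has no model companion.
However, they all have the same theory.
This theory is decidable and has NIP.
It eliminates quantifiers after adding the relation $va=o(vb)$, which is uniformly definable in these fields.
\end{thm}

\noindent
In particular, an algorithm decides whether a finite system of algebraic differential equations and asymptotic inequalities over $\Q$ has a solution in some valued differential field with continuous derivation (Corollary~\ref{cor:alg}).

Theorem~\ref{thm:ec} rests on an AKE theorem for arbitrary linearly surjective residue fields.
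To state it, put
$$D_\gamma\ \coloneqq\ \{g^\dagger:\ g\in K^\x,\ |vg|\les|\gamma|\}\quad(\gamma\in\Gamma),\qquad \Gamma_0\ \coloneqq\ \{\gamma\in\Gamma:\ D_\gamma\subseteq\cO\}.$$
As $D_{2\gamma}\subseteq D_\gamma+D_\gamma$, the set $\Gamma_0$ is a convex subgroup of $\Gamma$.
It equals $\Gamma$ exactly when $K$ is monotone.

\begin{defn}
$K$ is \emph{full} if for every $\gamma\in\Gamma\setminus\Gamma_0$:
\begin{enumerate}
\item[(F1)] $D_\gamma$ is an $\cO$-submodule of $K$;
\item[(F2)] if $a\in D_\gamma$ and $va\notin\Gamma_0$, then $a^2\in D_\gamma$.
\end{enumerate}
\end{defn}

\noindent
This is a first-order condition.
It holds if $K$ is monotone, and also if $D_\gamma$ is a ring containing $\cO$ for each $\gamma\neq0$.
We shall see that every $K$ has a full d-henselian extension.
Define a relation on $\Gamma$ by
$$\alpha\ll\gamma\quad:\Longleftrightarrow\quad \gamma\neq0,\ \text{ and }\ \alpha=0\ \text{ or }\ va\les-|\alpha|\text{ for some }a\in D_\gamma.$$
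Then $\alpha\ll\gamma$ implies $\alpha=o(\gamma)$, and $\Gamma_0$ consists of the $\gamma$ such that $\alpha\ll\gamma$ for no $\alpha\neq0$.
Let $\rv\colon K\to\RV=K^\x/(1+\oo)\cup\{0\}$ be the natural map.
The \emph{leading term structure} $\RV(K)$ has three sorts: the differential field $\kk$, the multiplicative monoid $\RV$, and the ordered group $\Gamma$ with $\ll$.
They are linked by the inclusion $\kk\to\RV$, the valuation $\RV^\x\to\Gamma$, and the map $\rv(g)\mapsto\res(g^\dagger)$, defined for $vg\in\Gamma_0$.

\begin{thm}\label{thm:ake}
Let $K$ and $L$ be full and d-henselian.
\begin{enumerate}
\item $K\equiv L$ if and only if $\RV(K)\equiv\RV(L)$. When $\Gamma_0=\{0\}$, this holds if and only if $\kk\equiv\kk_L$ and $(\Gamma,\ll)\equiv(\Gamma_L,\ll)$.
\item If $K\subseteq L$, then this inclusion is elementary if and only if the induced map $\RV(K)\to\RV(L)$ is elementary.
\item Each formula $\varphi(x)$, where $x$ is a tuple of field variables, is equivalent in all full d-henselian fields to a formula $\chi\big(\rv P_1(x),\dots,\rv P_m(x)\big)$. Here the $P_i$ are differential polynomials over $\Z$ and $\chi$ is a formula about the leading term structure.
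\end{enumerate}
\end{thm}

\noindent
For $\Gamma_0=\Gamma$ this recovers the AKE theorems of Scanlon and Hakobyan.
It does not subsume \cite{PC2}, since the d-henselian pre-$H$-fields studied there are not full.
As an application, a field of formal WKB series is decidable (Example~\ref{ex:wkb}).
Some hypothesis like fullness is unavoidable, for leading terms do not determine the theory of an arbitrary d-henselian field (Example~\ref{ex:no}).

Our last theorem describes the maximal fields and does not assume fullness.
A \emph{cross-section} is a group morphism $s\colon\Gamma\to K^\x$ with $v\circ s=\mathrm{id}$.
One exists if $K$ is algebraically closed, real closed, or $\aleph_1$-saturated.

\begin{thm}\label{thm:hahn}
Suppose $K$ is spherically complete and has a cross-section, and $\kk$ is linearly surjective.
Then for some additive map $\lambda\colon\Gamma\to\Hahn{\Gamma}$, $K$ is isomorphic to the Hahn field $\Hahn{\Gamma}$ with the derivation
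\begin{equation}\label{eq:der}
\sum_\gamma c_\gamma t^\gamma\ \longmapsto\ \sum_\gamma\big(c_\gamma'+c_\gamma\lambda(\gamma)\big)t^\gamma.
\end{equation}
\end{thm}

\noindent
The general construction of spherically complete extensions in \cite{ADH2} gives no control over infinite sums, a drawback noted for $H$-fields in \cite[\S4]{ADH3}.
Derivations \eqref{eq:der} with $\lambda(\Gamma)\subseteq\kk$ are those of \cite{Ha}; see \cite{KM} for other derivations on Hahn fields that respect infinite sums.

The proofs have three ingredients.
The first is the differential-henselian configuration property of \cite{DPC}.
It was established for monotone fields in \cite{ADH}, for unions of convex subgroups of finite rank in \cite{DPC}, and for asymptotic fields in \cite{PC1}.
We need it in general, as a tool for extending embeddings, and prove it in \S\ref{sec:ext}.
The second, also in \S\ref{sec:ext}, is an analysis of value group extensions by iterated logarithmic derivatives, modeled on \cite[\S16.1]{ADH}.
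These two give Theorem~\ref{thm:hahn} in \S\ref{sec:hahn}.
The third, in \S\ref{sec:full}, is the main new idea: in a full field, one can prescribe the logarithmic derivative of an element while moving its leading term only by an automorphism of $\RV(K)$.
Theorems~\ref{thm:ake} and~\ref{thm:ec} are proved in \S\ref{sec:main}.

\subsection*{Additional notations and conventions}
The letters $d,m,n,r$ denote natural numbers, and $\Q\Gamma$ is the divisible hull of $\Gamma$.
The valuation and the derivation may be trivial.
We view $K$ as a structure for the language $\cL=\{0,1,+,-,\cdot,{}^{-1},\partial,\prece\}$ with $0^{-1}=0$.
Unless qualified, \emph{embedding} means $\cL$-embedding.

For $P\in K\{Y\}$, $P_d$ is its homogeneous part of degree $d$, $v(P)$ is the least valuation of its coefficients, $P_{+a}=P(a+Y)$, and $P_{\x a}=P(aY)$.
The \emph{complexity} of $P$ is the triple formed by its order $r$, its degree in $Y^{(r)}$, and its total degree.
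Complexities are compared lexicographically.
For pseudocauchy sequences (\emph{pc-sequences}) and pseudoconvergence $\pconv$ we refer to \cite[\S2.2, \S3.2]{ADH}.
A pc-sequence in $K$ is \emph{divergent} if it has no pseudolimit in $K$.

\section{Preliminaries}

Here we state the results from \cite{ADH} on which the proofs depend.

\subsection*{Dominant degree}
Let $P,Q\in K\{Y\}$ be nonzero.
Scaling $P$ to have valuation $0$ and reducing modulo $\oo$ gives its \emph{dominant part}, whose degree is the \emph{dominant degree} $\ddeg P$.
By \cite[\S4.5]{ADH}, $v(P_{+a})=v(P)$ for $a\prece1$, and $v_P(\gamma)\coloneqq v(P_{\x g})$ depends only on $\gamma=vg$.
We have $v_P(\gamma)=\min_dv_{P_d}(\gamma)$, and $\ddeg P_{\x g}$ is the largest $d$ attaining this minimum.

\begin{fact}[{\cite[6.1.3, 6.0.1, 6.6.6, 6.6.7]{ADH}}]\label{f:ddeg}\leavevmode
\begin{enumerate}
\item If $P$ is homogeneous of degree $d$ and $\alpha\neq\beta$, then $v_P(\alpha)-v_P(\beta)=d(\alpha-\beta)+o(\alpha-\beta)$.
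\item {\rm(Equalizer Theorem)} If $P$ and $Q$ are homogeneous of degrees $d>e$ and $(d-e)\Gamma=\Gamma$, then $v_P(\beta)=v_Q(\beta)$ for a unique $\beta\in\Gamma$.
\item If $g,h\in K^\x$, $h\prece g$, and $a-b\prece g$, then $\ddeg P_{+a,\x h}\les\ddeg P_{+a,\x g}=\ddeg P_{+b,\x g}$.
\end{enumerate}
\end{fact}

\noindent
By (1), $v_P-v_Q$ is strictly increasing when $P$ and $Q$ are homogeneous and $\deg P>\deg Q$.
Taking $P=Y'$ and $\beta=0$ in (1) gives \eqref{eq:small}.

If $K$ is d-henselian, then every $P$ with $\ddeg P=1$ has a zero in $\cO$, and $\kk$ lifts to a differential subfield of $\cO$ \cite[7.1.1, 7.1.3]{ADH}.
Moreover $K$ is henselian, and the definition applied to $Y'-a(1+Y)$ with $a\in\oo$ shows that $(1+\oo)^\dagger=\oo$.

\subsection*{Extensions}

\begin{fact}[{\cite[6.2.1, 7.1.5, 6.9.5, 7.0.2]{ADH}}]\label{f:ext}\leavevmode
\begin{enumerate}
\item On an algebraic valued field extension of $K$, the unique extension of $\partial$ is small.
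\item For each differential field extension $\kk_1$ of $\kk$, there is an extension $K_1$ of $K$ with value group $\Gamma$ and residue field $\kk_1$ that has the following property. If $L$ is a d-henselian extension of $K$, then every embedding $\kk_1\to\kk_L$ over $\kk$ is induced by an embedding $K_1\to L$ over $K$.
\item If $\kk$ is linearly surjective, then $K$ has a spherically complete immediate extension, and every such extension is d-henselian.
\end{enumerate}
\end{fact}

\noindent
A \emph{minimal differential polynomial} of a pc-sequence $(a_\rho)$ in $K$ is a $G\in K\{Y\}$ of least complexity such that $G(b_\sigma)\pconv0$ for some pc-sequence $(b_\sigma)$ in $K$ equivalent to $(a_\rho)$.
If there is none, then $(a_\rho)$ is of \emph{d-transcendental type}.

\begin{fact}[{\cite[6.9.1, 6.9.3]{ADH}}]\label{f:pc}
Suppose the derivation of $\kk$ is nontrivial, and let $(a_\rho)$ be a divergent pc-sequence in $K$.
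Let $G$ be a minimal differential polynomial of $(a_\rho)$, or $G=0$ if $(a_\rho)$ is of d-transcendental type.
Then $K$ has an immediate extension $K\langle a\rangle$ with $a_\rho\pconv a$ and $G(a)=0$, such that for every $b$ in an extension $L$ of $K$ with $a_\rho\pconv b$ and $G(b)=0$, there is an embedding $K\langle a\rangle\to L$ over $K$ sending $a$ to $b$.
\end{fact}

\noindent
The rest of this section is about valued fields only.
Let $E$ be a subfield of $K$.
A \emph{best approximation} to $x\in K$ in $E$ is an element $b\in E$ with $x-b\prece x-e$ for all $e\in E$.
If $x$ has none, then $x$ is a pseudolimit of a divergent pc-sequence in $E$.
If $K$ is immediate over $E$, then no $x\in K\setminus E$ has one.

\begin{fact}[{see \cite[\S3.1]{ADH}}]\label{f:val}
Let $f\colon E\to L$ be a valued field embedding, and let $(g_i)$ and $(h_i)$ be families in $K^\x$ and $L^\x$.
Suppose one of the following holds:
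\begin{enumerate}
\item the $vg_i$ are $\Q$-linearly independent over $\Gamma_E$, and $vg_i\mapsto vh_i$ extends the map induced by $f$ on $\Gamma_E$ to an embedding of ordered groups;
\item the families are single elements $g$ and $h$, with $vg\notin\Gamma_E$, $g^p\in E$, and $h^p=f(g^p)$ for a prime~$p$.
\end{enumerate}
Then $g_i\mapsto h_i$ extends $f$ to a valued field embedding of the field generated by the $g_i$ over $E$.
Each nonzero element of that field is $\sim e\prod_ig_i^{k_i}$ for some $e\in E^\x$ and $k_i\in\Z$, almost all zero.
\end{fact}

\section{Extending embeddings}\label{sec:ext}

\subsection*{Immediate extensions}
For the next two results, suppose the derivation of $\kk$ is nontrivial.
Let $(a_\rho)$ be a divergent pc-sequence in $K$ with minimal differential polynomial $G$ of order $r$, and take $K\langle a\rangle$ as in Fact~\ref{f:pc}.
Dropping some initial terms, we arrange that $\gamma_\rho\coloneqq v(a-a_\rho)$ is strictly increasing.
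Choose $g_\rho\in K$ with $vg_\rho=\gamma_\rho$.
For nonzero $Q\in K\{Y\}$, Fact~\ref{f:ddeg}(3) shows that
$$\ddeg Q_{+a_\rho,\x g_\rho}\ =\ \ddeg Q_{+a,\x g_\rho}$$
is nonincreasing in $\rho$.
Its eventual value is the \emph{dominant degree in the cut} from \cite[\S2]{DPC}, denoted by $\ddeg_{\bm a}Q$.
The following lemma is essentially known; compare \cite[\S2]{PC1}.

\begin{lem}\label{l:lower}
If $Q\in K\{Y\}$ is nonzero and of lower complexity than $G$, then $\ddeg_{\bm a}Q=0$. In particular, $Q(a)\neq0$.
\end{lem}
\begin{proof}
Suppose $\ddeg_{\bm a}Q\ges1$ and put $R=Q_{+a}-Q(a)$.
Since $a-a_{\rho+1}\prec g_\rho$, we have
$$v(Q_{+a_{\rho+1},\x g_\rho})\ =\ v(Q_{+a,\x g_\rho})\ =\ v_R(\gamma_\rho),$$
and this is strictly increasing in $\rho$ by Fact~\ref{f:ddeg}(1).
As the derivation of $\kk$ is nontrivial, no nonzero differential polynomial over $\kk$ vanishes on all of $\kk^\x$ \cite[\S4.2]{ADH}.
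So there is $u_\rho\asymp1$ in $K$ such that $b_\rho\coloneqq a_{\rho+1}+g_\rho u_\rho$ satisfies $v\big(Q(b_\rho)\big)=v_R(\gamma_\rho)$.
Then $v(a-b_\rho)=\gamma_\rho$, so $(b_\rho)$ is a pc-sequence equivalent to $(a_\rho)$.
Also $Q(b_\rho)\pconv0$, against the minimality of $G$.
Finally, $Q(a)=0$ would force $\ddeg_{\bm a}Q\ges1$.
\end{proof}

\noindent
Lowering the degree by partial differentiation is classical, and is combined with equalizers in \cite[Chapter~14]{ADH} and \cite{PC1}.
Below we differentiate after conjugating by an equalizer that lies beyond all $\gamma_\rho$, so that a single partial derivative works for every $\rho$.

\begin{prop}\label{p:one}
$\ddeg_{\bm a}G=1$.
\end{prop}
\begin{proof}
Put $P=G_{+a}$ and $d=\ddeg_{\bm a}G$.
We may assume $\ddeg P_{\x g_\rho}=d$ for all $\rho$.
From $P_0=0$ we get $d\ges1$.
By Lemma~\ref{l:lower}, $(\partial G/\partial Y^{(r)})(a)\neq0$, so $P_1\neq0$.

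Suppose $d\ges2$.
We work in an algebraic closure of $K\langle a\rangle$, whose value group is $\Q\Gamma$.
For each $e<d$ with $P_e\neq0$, Fact~\ref{f:ddeg}(2) gives $\beta_e\in\Q\Gamma$ with $v_{P_d}(\beta_e)=v_{P_e}(\beta_e)$.
Let $\beta$ be the least of these; there is at least one, since $P_1\ne0$.
As $v_{P_d}-v_{P_e}$ is strictly increasing and $v_{P_d}(\gamma_\rho)\les v_{P_e}(\gamma_\rho)$, we have
$$\gamma_\rho\les\beta\ \text{ for all }\rho,\qquad v_{P_d}(\beta)\les v_{P_e}(\beta)\ \text{ for all }e<d.$$
Take $h$ with $vh=\beta$ and $h^m\in K$ for some $m\ges1$.
Then $\ddeg P_{\x h}\les d$ by Fact~\ref{f:ddeg}(3), and so $\ddeg P_{\x h}=d$.

Choose $i\les r$ such that $Y^{(i)}$ occurs in a monomial of degree $d$ of the dominant part of $P_{\x h}$.
Since $\kk$ has characteristic $0$, the polynomial $\partial P_{\x h}/\partial Y^{(i)}$ has dominant degree $d-1$.
By the chain rule,
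$$\frac{\partial P_{\x h}}{\partial Y^{(i)}}\ =\ h\cdot Q_{+a,\x h},\qquad\text{where}\quad Q\ \coloneqq\ \sum_{j=i}^r\binom ji\frac{h^{(j-i)}}{h}\,\frac{\partial G}{\partial Y^{(j)}}.$$
From $h^\dagger\in K$ we get $h^{(n)}/h\in K$ for all $n$, so $Q\in K\{Y\}$.
It is nonzero and has lower complexity than $G$.
But $\ddeg Q_{+a,\x g_\rho}\ges\ddeg Q_{+a,\x h}=d-1\ges1$ for all $\rho$, contradicting Lemma~\ref{l:lower}.
\end{proof}

\begin{cor}\label{c:step}
Let $K$ and $L$ be d-henselian, with $L$ spherically complete or $|K|^+$-saturated.
Let $E$ be a differential subfield of $K$ with $\kk_E=\kk$, and let $f\colon E\to L$ be an embedding.
\begin{enumerate}
\item If some $x\in K$ has no best approximation in $E$, then $f$ extends to an embedding of a proper immediate extension of $E$ inside $K$.
\item If $K$ is immediate over $E$, then $f$ extends to an embedding $K\to L$.
\end{enumerate}
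\end{cor}
\begin{proof}
Part (2) follows from (1) by Zorn's lemma.
For (1), identify $E$ with $f(E)$, and take a divergent pc-sequence $(a_\rho)$ in $E$ with $a_\rho\pconv x$.
It also has a pseudolimit in $L$.
If it is of d-transcendental type, we are done by Fact~\ref{f:pc}.
Otherwise, let $G$ be a minimal differential polynomial of $(a_\rho)$ over $E$.
By Fact~\ref{f:pc} it suffices to show that each of $K$ and $L$ contains a pseudolimit of $(a_\rho)$ that is a zero of $G$.
We do so for $K$, following \cite[Lemma~4.1]{DPC}; the same argument applies to $L$.

Put $P=G_{+x}$ and take $g_\rho\asymp x-a_\rho$ in $E$.
By Proposition~\ref{p:one} and Fact~\ref{f:ddeg}(3), $\ddeg P_{\x g_\rho}=1$ eventually.
We may assume $P_0\neq0$, so the Equalizer Theorem gives $h\in K^\x$ with $v_{P_1}(vh)=v(P_0)$.
Eventually $v(P_0)\ges v_{P_1}(vg_\rho)$, and thus $h\prece g_\rho$.
Hence $\ddeg P_{\x h}\les1$, with equality by the choice of $h$.
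Take a zero $z\in\cO$ of $P_{\x h}$.
Then $G(x+hz)=0$ and $a_\rho\pconv x+hz$.
\end{proof}

\subsection*{Enlarging the value group}

\begin{lem}\label{l:chain}
Let $K$ be d-henselian and $E$ a differential subfield with $\kk_E=\kk$.
Suppose that $\Gamma/\Gamma_E$ is torsion-free and nontrivial, and that every element of $K$ has a best approximation in $E$.
Let $A\subseteq E$ satisfy $E=A+\oo_E$.
Then one of the following holds:
\begin{enumerate}
\item[(I)] there is $g\in K^\x$ with $vg\notin\Gamma_E$ and $g^\dagger\in A$;
\item[(II)] there are $g_0,g_1,\ldots\in K^\x$ and $a_0,a_1,\ldots\in A$ such that the $vg_n$ are $\Q$-linearly independent over $\Gamma_E$ and, for all $m\ges1$, $e\in E^\x$, and $j>n$,
$$g_n^\dagger=a_n+g_{n+1},\qquad 1\prec g_{n+1}\prece(g_n^m/e)^\dagger,\qquad vg_j=o\big(v(g_n^m/e)\big).$$
\end{enumerate}
\end{lem}
\begin{proof}
Assume (I) fails, and let $g\in K^\x$ with $vg\notin\Gamma_E$.
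Since $\oo=(1+\oo)^\dagger$, we have $g^\dagger\notin A+\oo=E+\oo$.
Let $a$ be a best approximation to $g^\dagger$ in $E$, and put $h=g^\dagger-a$.
Then $h\notin\oo$, so after changing $a$ by an element of $\oo_E$ we may assume $a\in A$.
If $vh\in\Gamma_E$, then $h\sim b$ for some $b\in E$, and $a+b$ is a better approximation.
Thus $vh\notin\Gamma_E$, and in particular $h\succ1$.
For $m\ges1$ and $e\in E^\x$ we have $h\prece g^\dagger-e^\dagger/m\asymp(g^m/e)^\dagger$, so $vh=o\big(v(g^m/e)\big)$ by \eqref{eq:small}.

Iterating the passage from $g$ to $h$ yields $g_n$ and $a_n$ with the first two displayed properties and with $vg_{n+1}=o\big(v(g_n^m/e)\big)$.
In particular $vg_{n+1}=o(vg_n)$, which gives the third.
The third property rules out any relation $v(g_n^m/e)=\sum_{j>n}k_j\,vg_j$, and this is the linear independence.
\end{proof}

\section{Differential Hahn fields}\label{sec:hahn}

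Let $\kk$ be any differential field of characteristic $0$, let $\Gamma$ be any ordered abelian group, and put $H=\Hahn\Gamma$.
Let $H^{\les}$ consist of the series whose support has no positive element, so $H=H^{\les}\oplus\oo_H$.
An additive map $\lambda\colon\Gamma\to H^{\les}$ is \emph{admissible} if $v\big(\lambda(\gamma)\big)=o(\gamma)$ whenever $\lambda(\gamma)\neq0$.
In that case every element of $\supp\lambda(\gamma)$ is $o(\gamma)$.

\begin{lem}
If $\lambda$ is admissible, then \eqref{eq:der} defines a small derivation on $H$ that extends the derivation of $\kk$ and commutes with infinite sums.
\end{lem}
\begin{proof}
We show that $\big(\lambda(\gamma)t^\gamma\big)_{\gamma\in S}$ is summable for each well-ordered $S\subseteq\Gamma$.
Otherwise there are distinct pairs $(\gamma_n,\sigma_n)$ with $\gamma_n\in S$, $\sigma_n\in\supp\lambda(\gamma_n)$, and $\gamma_n+\sigma_n$ nonincreasing.
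Passing to a subsequence, we may assume that $\gamma_n$ is nondecreasing.
Then $\sigma_n$ is strictly decreasing, so $\sigma_n\notin\supp\lambda(\gamma_0)$ for some $n$.
For this $n$ we have $\sigma_n\in\supp\lambda(\gamma_n-\gamma_0)$, and hence $\sigma_n=o(\gamma_n-\gamma_0)$.
This contradicts $0\les\gamma_n-\gamma_0\les\sigma_0-\sigma_n\les|\sigma_n|$.

Thus \eqref{eq:der} is well defined and commutes with infinite sums.
It obeys the Leibniz rule on terms $ct^\gamma$, hence on all series.
It is small because $\lambda(\gamma)t^\gamma\prec1$ for $\gamma>0$.
\end{proof}

\noindent
We write $\Hahn\Gamma_\lambda$ for the resulting \emph{differential Hahn field}.
By Fact~\ref{f:ext}(3), it is d-henselian if $\kk$ is linearly surjective.

\begin{proof}[Proof of Theorem~\ref{thm:hahn}]
The field $K$ is d-henselian.
Fix a cross-section $s$, and identify $\kk$ with a lift in $K$.
Consider triples $(\Lambda,\lambda,j)$, where $\Lambda$ is a subgroup of $\Gamma$, $\lambda$ is admissible on $\Lambda$, and $j\colon\Hahn\Lambda_\lambda\to K$ is an embedding over $\kk$ with $j(t^\gamma)\sim s(\gamma)$ for all $\gamma\in\Lambda$.
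There is such a triple with $\Lambda=\{0\}$.
Given a chain of triples, the Hahn field on $\bigcup_i\Lambda_i$ is immediate over $\bigcup_i\Hahn{\Lambda_i}$, so the chain has an upper bound by Corollary~\ref{c:step}(2).
Let $(\Lambda,\lambda,j)$ be maximal, and put $H=\Hahn\Lambda_\lambda$ and $E=j(H)$.
As $E$ is spherically complete, every element of $K$ has a best approximation in $E$.
So it is enough to prove $\Lambda=\Gamma$.

Suppose $\Lambda\neq\Gamma$.
We claim that there are a group $\Lambda_1$ with $\Lambda\subsetneq\Lambda_1\subseteq\Gamma$ and an extension of $j$ to a valued field embedding $j_1$ of the subfield $F=H(t^{\Lambda_1})$ of $H_1=\Hahn{\Lambda_1}$ into $K$, such that
$$j_1(t^\gamma)\sim s(\gamma)\quad\text{and}\quad j_1(t^\gamma)^\dagger\in j_1(F\cap H_1^{\les})\qquad\text{for all }\gamma\in\Lambda_1.$$
It suffices to check these two conditions for generators of $\Lambda_1$ over $\Lambda$.

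Suppose first that $\gamma\in\Gamma\setminus\Lambda$ and $p\gamma\in\Lambda$ for a prime $p$.
By henselianity there is $g\sim s(\gamma)$ with $g^p=j(t^{p\gamma})$, so $g^\dagger=j\big(\lambda(p\gamma)/p\big)$.
Take $\Lambda_1=\Lambda+\Z\gamma$ and $j_1(t^\gamma)=g$, using Fact~\ref{f:val}.

If instead $\Gamma/\Lambda$ is torsion-free, apply Lemma~\ref{l:chain} with $A=j(H^{\les})$.
In case (II), put $\gamma_n=vg_n$ and write $g_n=c_ny_n$ with $c_n\in\kk^\x$ and $y_n\sim s(\gamma_n)$.
Take $\Lambda_1=\Lambda+\sum_n\Z\gamma_n$ and $j_1(t^{\gamma_n})=y_n$.
This works because $y_n^\dagger=a_n-c_n^\dagger+c_{n+1}y_{n+1}$ and $\gamma_{n+1}<0$.
Case (I) is the same, with a single generator and without the last term.
The claim is proved.

Now $\lambda_1(\gamma)\coloneqq j_1^{-1}\big(j_1(t^\gamma)^\dagger\big)$ defines an additive extension of $\lambda$ to $\Lambda_1$, which is admissible by \eqref{eq:small}.
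For the corresponding derivation on $H_1$, the field $F$ is a differential subfield.
The map $j_1$ commutes with the derivations, since it does so on $H$ and on the $t^\gamma$.
By Corollary~\ref{c:step}(2), $j_1$ extends to $H_1$, contradicting maximality.
\end{proof}

\begin{cor}
$K$ is d-henselian if and only if it is existentially closed in some differential Hahn field with linearly surjective coefficient field.
Every $K$ embeds into a differential Hahn field.
\end{cor}
\begin{proof}
Being d-henselian is a $\forall\exists$-property, which gives one direction.
Suppose $K$ is d-henselian.
Let $K_1$ be an $\aleph_1$-saturated elementary extension of $K$, and $H$ a spherically complete immediate extension of $K_1$.
Then $H$ has a cross-section, so it is isomorphic to a differential Hahn field.
By Corollary~\ref{c:step}(2), it embeds over $K_1$ into an elementary extension of $K_1$.
Hence $K$ is existentially closed in $H$.
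The last statement follows because every $K$ has a d-henselian extension, by Fact~\ref{f:ext}.
\end{proof}

\section{Full fields}\label{sec:full}

In this section $K$ is full.
For $\gamma\notin\Gamma_0$, the $\cO$-module $D_\gamma$ has an element outside $\cO$, so
\begin{equation}\label{eq:D}
D_\gamma\ =\ \{a\in K:\ a\prece1\ \text{ or }\ va\ll\gamma\}.
\end{equation}
Thus membership in $D_\gamma$ can be read off in $\RV(K)$.

\begin{lem}\label{l:full}
Let $\gamma\in\Gamma\setminus\Gamma_0$.
\begin{enumerate}
\item For each $n\ges1$, every element of $D_\gamma$ equals $g^\dagger$ for some $g\in K^\x$ with $n|vg|\les|\gamma|$.
\item $D_\gamma$ depends only on the archimedean class of $\gamma$.
\end{enumerate}
Moreover, an automorphism $\tau$ of the ordered group $\Gamma$ preserves $\ll$ if it is the identity on $\Gamma_0$ and maps each archimedean class to itself.
\end{lem}
\begin{proof}
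Let $B$ be the union of the chain of all $D_\beta$ with $n|\beta|\les|\gamma|$.
Cutting the interval $[-|\gamma|,|\gamma|]$ of $\Q\Gamma$ into $2n$ pieces of equal length shows that $D_\gamma$ is covered by finitely many translates of $B$.
So the subgroup generated by $B$ has finite index in the divisible group $D_\gamma$, and hence equals $D_\gamma$.
In particular $B\not\subseteq\cO$.
Then $B$ is the union of a chain of $\cO$-modules by (F1), and so $B=D_\gamma$.
This proves (1), and (2) follows.

If $\beta\in\Gamma_0$, then $\alpha\ll\beta$ just says $\alpha=0\neq\beta$, which $\tau$ preserves.
If $\beta\notin\Gamma_0$, then $\alpha\ll\beta\Leftrightarrow\alpha\ll\tau\beta$ by (2).
Also $\alpha\ll\beta\Leftrightarrow\tau\alpha\ll\beta$: this is trivial for $\alpha\in\Gamma_0$, and for $\alpha\notin\Gamma_0$ it holds because $\alpha\ll\beta$ implies $2\alpha\ll\beta$ by (F2).
\end{proof}

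\noindent
By (1), a full field that is not monotone has a nonzero constant of nonzero valuation.

We come to the key lemma.
If $g^\dagger=b$, then $mb-e^\dagger=(g^m/e)^\dagger$ lies in $D_{v(g^m/e)}$ for all $m\ges1$ and $e\in K^\x$.
The lemma says that, away from $\Gamma_0$, these are the only constraints that $b$ puts on the type of $\rv(g)$.

\begin{lem}\label{l:key}
Suppose $K$ is $\kappa$-saturated with $\kappa>\aleph_0$, and let $M$ be a subgroup of $K^\x$ with $|M|<\kappa$.
Let $h\in K^\x$ and $b\in K$ be such that for all $m\ges1$ and $e\in M$,
$$v(h^m/e)\notin\Gamma_0\qquad\text{and}\qquad mb-e^\dagger\in D_{v(h^m/e)}.$$
Then there are $g\in K^\x$ with $g^\dagger=b$ and an automorphism of $\RV(K)$ that fixes $\rv(M)$ pointwise and sends $\rv(h)$ to $\rv(g)$.
\end{lem}
\begin{proof}
Put $c=b-h^\dagger$ and $S=\{v(h^m/e):m\ges1,\ e\in M\}$.
For $\delta=v(h^m/e)\in S$ we have $mc=(mb-e^\dagger)-(h^m/e)^\dagger\in D_\delta$, so $\Q c\subseteq D_\delta$.

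We first find $u_1,u_2,\ldots\in K^\x$ such that
$$u_1^\dagger=c,\qquad u_{n+1}^{n+1}=u_n,\qquad n|vu_1|\les|\delta|\qquad(n\ges1,\ \delta\in S).$$
By saturation it suffices to satisfy finitely many of these conditions.
Say they involve only $n<N$, and let $\delta$ have least absolute value among the elements of $S$ that occur.
Lemma~\ref{l:full}(1) gives $y$ with $y^\dagger=c/N!$ and $N\cdot N!\,|vy|\les|\delta|$, and then $u_n=y^{N!/n!}$ for $n\les N$ will do.

Put $u=u_1$, so $vu=o(\delta)$ for all $\delta\in S$.
The $u_n$ give a group morphism $q\mapsto u^q$ from $\Q$ to $K^\x$ with $u^{1/n!}=u_n$.
Let $\Delta$ be the smallest convex subgroup of $\Q\Gamma$ containing $\Gamma_0$ and $vu$.
It is disjoint from $S$, so $vh$ is not in the $\Q$-subspace $\Q\,v(M)+\Delta$.
Choose a $\Q$-linear map $\mu\colon\Q\Gamma\to\Q$ that vanishes on this subspace and has $\mu(vh)=1$.
Define
$$\sigma(x)\ \coloneqq\ x\cdot\rv\big(u^{\mu(vx)}\big)\qquad(x\in\RV^\x).$$
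Since $\mu(vu)=0$, this is a group automorphism, whose inverse is obtained by replacing $\mu$ with $-\mu$.
It fixes $\rv(M)$ pointwise, as well as every $x$ with $vx\in\Delta$.
The latter include $\kk^\x$ and the domain of the map $\rv(g)\mapsto\res(g^\dagger)$.
On $\Gamma$ it induces $\gamma\mapsto\gamma+\mu(\gamma)vu$, which fixes each $\gamma\in\Gamma\cap\Delta$ and changes every other $\gamma$ by $o(\gamma)$.
This map therefore preserves the ordering and the archimedean classes, and also $\ll$ by Lemma~\ref{l:full}.
So $\sigma$ gives an automorphism of $\RV(K)$.
Finally, $g=hu$ satisfies $g^\dagger=b$ and $\rv(g)=\sigma(\rv h)$.
\end{proof}

\section{Main results}\label{sec:main}

\subsection*{The Ax--Kochen--Ershov theorem}
In this subsection $K$ and $L$ are full and d-henselian.
An embedding $f\colon E\to L$ of a differential subfield $E$ of $K$ induces a map $\bar f$ on $\kk_E$, $\rv(E)$, and $\Gamma_E$.
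We call $f$ \emph{good} if $\bar f$ is a partial elementary map from $\RV(K)$ to $\RV(L)$.

\begin{prop}\label{p:embed}
If $L$ is $|K|^+$-saturated, then every good map extends to a good map $K\to L$.
\end{prop}
\begin{proof}
By Zorn's lemma it suffices to show that a maximal good map $f\colon E\to L$ has $E=K$.
By saturation, $\bar f$ extends to an elementary embedding $\theta\colon\RV(K)\to\RV(L)$.

\medskip\noindent
\emph{Step 1: $\kk_E=\kk$.}
Apply Fact~\ref{f:ext}(2) to $E$ and the extension $\kk$ of $\kk_E$.
This gives a differential subfield $E_1\supseteq E$ of $K$ with value group $\Gamma_E$ and residue field $\kk$, and an extension of $f$ to $E_1$ that induces $\theta$ on $\kk$.
As $\rv(E_1)=\kk\cdot\rv(E)$, this extension is good.
Hence $E_1=E$.

\medskip\noindent
\emph{Step 2: Every element of $K$ has a best approximation in $E$.}
This follows from Corollary~\ref{c:step}(1), since passing to an immediate extension does not change $\bar f$.

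\medskip\noindent
\emph{Step 3: $\Gamma/\Gamma_E$ is torsion-free.}
Otherwise there are $g\in K^\x$ and a prime $p$ with $vg\notin\Gamma_E$ and $p\,vg\in\Gamma_E$.
By Step~1 and henselianity we can arrange $g^p\in E$.
Take $h\in L$ with $\rv(h)=\theta(\rv g)$.
Then $h^p\sim f(g^p)$, so we can arrange $h^p=f(g^p)$ without changing $\rv(h)$.
By Fact~\ref{f:val}, $g\mapsto h$ extends $f$ to a valued field embedding of $E(g)$ that induces a restriction of $\theta$.
It commutes with the derivations because $g$ is algebraic over $E$.
This contradicts maximality.

\medskip\noindent
\emph{Step 4: $\Gamma_0\subseteq\Gamma_E$.}
Suppose $vg\in\Gamma_0\setminus\Gamma_E$.
Then $g^\dagger\in\cO=\cO_E+\oo$, so after multiplying $g$ by an element of $1+\oo$ we have $g^\dagger=a\in\cO_E$.
Take $h\in L$ with $\rv(h)=\theta(\rv g)$.
Since $\theta$ respects the map $\rv(g)\mapsto\res(g^\dagger)$, we get $h^\dagger-f(a)\prec1$.
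Multiplying $h$ by an element of $1+\oo_L$, we arrange $h^\dagger=f(a)$.
By Step~3 and Fact~\ref{f:val}, $g\mapsto h$ extends $f$ to a good map on the differential field $E(g)$, a contradiction.

\medskip\noindent
\emph{Step 5: $\Gamma_E=\Gamma$.}
Suppose not, and apply Lemma~\ref{l:chain} with $A=E$.
By Steps~3 and~4,
\begin{equation}\label{eq:out}
v(g^m/e)\notin\Gamma_0\qquad\text{whenever }vg\notin\Gamma_E,\ m\ges1,\ e\in E^\x.
\end{equation}

In case (I) we have $g$ with $vg\notin\Gamma_E$ and $g^\dagger=a\in E$.
For $m\ges1$ and $e\in E^\x$, the element $ma-e^\dagger$ of $E$ lies in $D_{v(g^m/e)}$.
By \eqref{eq:D}, this and \eqref{eq:out} are part of the type of $\rv(g)$ over $\rv(E)$ in $\RV(K)$.
So if $\rv(h)=\theta(\rv g)$, then Lemma~\ref{l:key} applies in $L$ to $h$, $M=f(E^\x)$, and $b=f(a)$.
It yields $g^*\in L^\x$ with $(g^*)^\dagger=f(a)$ such that $\rv(g)\mapsto\rv(g^*)$ extends $\bar f$ to a partial elementary map.
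By Fact~\ref{f:val}, $g\mapsto g^*$ extends $f$ to a good map on $E(g)$, a contradiction.

Now assume case (II), with $g_n$ and $a_n$ as given there.
Call a family $(h_j)_{j\in J}$ in $L^\x$ \emph{correct} if $\rv(g_j)\mapsto\rv(h_j)$, for $j\in J$, extends $\bar f$ to a partial elementary map.
It is enough to find a correct family $(h_n)_{n\ges0}$ with $h_n^\dagger=f(a_n)+h_{n+1}$ for all $n$.
For then $g_n\mapsto h_n$ extends $f$ to a good map on the differential field $E(g_0,g_1,\dots)$, by Fact~\ref{f:val}.
By saturation, we only need, for each $N$, a correct family $(h_0,\dots,h_N)$ satisfying these equations for $n<N$.

We construct it downwards, starting from any correct $h_N$.
Suppose $(h_{n+1},\dots,h_N)$ is correct.
By saturation, take $h$ such that $(h,h_{n+1},\dots,h_N)$ is correct, with $h$ in position $n$.
Let $M$ be the group generated by $f(E^\x)$ and $h_{n+1},\dots,h_N$, and put $b=f(a_n)+h_{n+1}$.
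If Lemma~\ref{l:key} applies to $h$, $M$, $b$, then it provides the required $h_n$.

To verify its hypothesis, let $m\ges1$ and $e=f(e_0)\prod_{j=n+1}^Nh_j^{k_j}$, with $e_0\in E^\x$ and $k_j\in\Z$.
Put $\delta=v(g_n^m/e_0)$, so $\delta\notin\Gamma_0$ by \eqref{eq:out}.
From (II) we get
$$vg_j=o(\delta)\ \text{ for }j>n,\qquad g_{n+1}\in D_\delta,\qquad ma_n-e_0^\dagger\ =\ (g_n^m/e_0)^\dagger-mg_{n+1}\ \in\ D_\delta.$$
By \eqref{eq:D} and correctness, these facts transfer to $L$.
That is, $\delta^*\coloneqq v\big(h^m/f(e_0)\big)$ lies outside $(\Gamma_L)_0$, and
$$vh_j=o(\delta^*)\ \text{ for }n<j\les N,\qquad h_{n+1}\in D_{\delta^*},\qquad f(ma_n-e_0^\dagger)\in D_{\delta^*}.$$
The first of these shows that $v(h^m/e)$ is in the archimedean class of $\delta^*$, hence outside $(\Gamma_L)_0$.
It also shows that $h_j^\dagger\in D_{\delta^*}$ for $n<j\les N$.
Using Lemma~\ref{l:full}(2), we conclude that
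$$mb-e^\dagger\ =\ f(ma_n-e_0^\dagger)+mh_{n+1}-\sum_{j=n+1}^Nk_jh_j^\dagger\ \in\ D_{\delta^*}\ =\ D_{v(h^m/e)}.$$
This finishes Step~5.

\medskip\noindent
By Steps~1 and~5, $K$ is immediate over $E$, and so $E=K$ by Step~2.
\end{proof}

\begin{cor}\label{c:elem}
Every good map is a partial elementary map from $K$ to $L$.
\end{cor}
\begin{proof}
By Proposition~\ref{p:embed}, a good map $f$ extends to a good map $K\to L_1$, for some elementary extension $L_1$ of $L$.
The inverse of the latter is good, so it extends to a good map $L_1\to K_1$, for some elementary extension $K_1$ of $K$.
Continuing in this way produces two elementary chains and an isomorphism between their unions that extends $f$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ake}]
The forward implications in (1) and (2) hold because $\RV(K)$ is uniformly interpretable in $K$.
For the converses, apply Corollary~\ref{c:elem} to the identity of $\Q$ and to the inclusion $K\to L$, respectively.
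For the second sentence of (1), we may assume $K$ and $L$ are $\aleph_1$-saturated and so have cross-sections.
Then $\RV^\x\cong\kk^\x\x\Gamma$.
If $\Gamma_0=\{0\}$, this interprets $\RV(K)$ uniformly in the disjoint union of $\kk$ and $(\Gamma,\ll)$.

The formulas described in (3) are closed under boolean combinations.
If tuples $a$ in $K$ and $b$ in $L$ satisfy the same such formulas, then $a\mapsto b$ defines a good map $\Q\langle a\rangle\to L$.
So $a$ and $b$ have the same type, and (3) follows by compactness.
\end{proof}

\noindent
Since the full d-henselian fields have a recursive axiomatization, (1) shows that such a field $K$ has decidable theory whenever $\RV(K)$ does.

\subsection*{Existentially closed fields}
The relation $\alpha=o(\gamma)$ is not preserved under ultrapowers, so we replace it by its first-order properties.
A \emph{scale} on $\Gamma$ is a relation $\lhd$ for which there is a map $w$ from $\Gamma$ to a totally ordered set with
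$$\alpha\lhd\beta\ \Leftrightarrow\ w\alpha<w\beta,\qquad \alpha\neq0\ \Rightarrow\ w0<w\alpha,\qquad |\alpha|\les2|\beta|\ \Rightarrow\ w\alpha\les w\beta.$$
We call $w\alpha$ the \emph{class} of $\alpha$.
Note that $\alpha\lhd\beta$ implies $\alpha=o(\beta)$, and that a scale extends uniquely to $\Q\Gamma$.
The scale is \emph{dense} if $w(\Gamma\setminus\{0\})$ is a nonempty dense order without endpoints.
Being a scale and being dense are first-order conditions on $\lhd$.
The relation $\alpha=o(\beta)$ is the \emph{archimedean scale}.

A \emph{scaled field} is a valued differential field with small derivation and a scale $\lhd$ on its value group, such that $v(g^\dagger)\lhd vg$ whenever $g^\dagger\succ1$.
By \eqref{eq:small}, every $K$ is a scaled field for the archimedean scale.

\begin{defn}
$K$ is \emph{closed} if it is algebraically closed, d-henselian, and full, $\kk$ is differentially closed, and $\ll$ is a dense scale on $\Gamma$.
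Let $\Tcl$ be the theory of closed fields.
\end{defn}

\noindent
A closed field has $\Gamma_0=\{0\}$ and is a scaled field for $\ll$.
We view scaled fields as structures for the language $\cL_\ll$, which adds to $\cL$ a symbol for the relation ``$a,b\neq0$ and $va\lhd vb$''.

\begin{lem}\label{l:exp}
Let $K$ be a scaled field and $\gamma\in\Gamma\cup\{\infty\}$ positive, with the convention that $\Gamma\lhd\infty$.
Put $\Delta=\{\alpha\in\Gamma:\alpha\lhd\gamma\}$, and let $a\in K$ satisfy $a\prece1$ or $va\in\Delta$.
Then $K$ has a scaled field extension $K(g)$ with $g^\dagger=a$, $g\prec1$, and $\Delta\lhd vg\lhd\gamma$.
Its scale is archimedean if that of $K$ is.
\end{lem}
\begin{proof}
Order $\Gamma\oplus\Z\xi$ as follows.
If $k=0$ or $\alpha\notin\Delta$, then $\alpha+k\xi$ has the sign and class of $\alpha$.
Otherwise it has the sign of $k$ and a new class, placed between the classes of $\Delta$ and those of $\Gamma\setminus\Delta$.
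This defines a scale, which is archimedean if the given one is.
Let $g$ be transcendental over $K$, and extend the valuation and derivation by $vg=\xi$ and $g'=ag$.

Consider a term $x=eg^k$ with $e\in K^\x$ and $k\in\Z$.
We claim that $x^\dagger\prece1$ or $v(x^\dagger)\lhd vx$.
For $k=0$ this is given.
For $k\neq0$, the class of $vx$ is the larger of those of $ve$ and $\xi$, so the claim follows from $x^\dagger=e^\dagger+ka$.
Hence $x\prec1$ implies $x'\prec1$.
Also $x\asymp1$ implies $x\in K$, and so $x'\prece1$.

The same two implications follow for $x\in K[g,g^{-1}]$, where the valuation is the least valuation of a term.
Each element of $K(g)$ is a quotient $p/q$ of such elements with $q\asymp1$, so the derivation of $K(g)$ is small.
Each nonzero element is a term times some $y\sim1$, and $y^\dagger\prec1$.
Thus $K(g)$ is a scaled field.
\end{proof}

\begin{prop}\label{p:closed}
Every scaled field $(K,\lhd)$ has a closed extension on which $\ll$ extends $\lhd$.
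If $\lhd$ is the archimedean scale, then $\ll$ can be taken to be the archimedean scale.
\end{prop}
\begin{proof}
Any extension $L$ of $K$ with $\Gamma_L\subseteq\Q\Gamma$ is a scaled field.
Indeed, for $g\in L^\x$ we have $g^n=eu$ with $n\ges1$, $e\in K^\x$, and $u\asymp1$, so $ng^\dagger-e^\dagger\prece1$.
By the three parts of Fact~\ref{f:ext}, applied in turn, there is such an $L$ with value group $\Q\Gamma$ that is spherically complete and has differentially closed residue field.
This $L$ is d-henselian and algebraically closed.

Build a chain of scaled fields $K=K_0\subseteq K_1\subseteq\cdots$ by alternating this construction with transfinite applications of Lemma~\ref{l:exp}, one for each pair $(\gamma,a)$ from the previous stage.
The union is algebraically closed and d-henselian, its residue field is differentially closed, and its scale is dense.
For $\gamma\neq0$ in its value group we have $D_\gamma=\{a:a\prece1\text{ or }va\lhd\gamma\}$: the inclusion $\subseteq$ holds in every scaled field, and $\supseteq$ holds by construction.
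This set is a ring containing the valuation ring, so the union is full and $\ll$ coincides with $\lhd$.
Each step preserves the property that the scale is archimedean.
\end{proof}

\noindent
The next lemma is standard for valued ordered vector spaces, but we include the proof.

\begin{lem}\label{l:scale}
The theory of divisible ordered abelian groups with a dense scale eliminates quantifiers in the language $\{0,+,-,<,\lhd\}$, is complete, and has NIP.
\end{lem}
\begin{proof}
Let $\Gamma$ and $\Gamma^*$ be models with $\Gamma^*$ being $|\Gamma|^+$-saturated, and let $\Lambda\neq\Gamma$ be a common substructure.
We may assume $\Lambda$ is divisible, and must embed a larger subgroup of $\Gamma$ into $\Gamma^*$ over $\Lambda$.
If some $\gamma>0$ in $\Gamma$ has $w\gamma\notin w(\Lambda)$, send it to any $\gamma^*>0$ whose class realizes the same cut in $w(\Lambda)$.
This embeds $\Lambda+\Q\gamma$, since $\alpha+q\gamma$ has the sign and class of its summand of larger class.

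So assume $w(\Gamma)=w(\Lambda)$, and let $\gamma\in\Gamma\setminus\Lambda$.
We need $x\in\Gamma^*$ such that $x-\alpha$ has the sign and class of $\gamma-\alpha$ for all $\alpha\in\Lambda$.
By saturation it suffices to treat the $\alpha$ in a finite nonempty set $F\subseteq\Lambda$.
Let $\alpha_0\in F$ be closest to $\gamma$, say $\alpha_0<\gamma$.
Choose $\eta>0$ in $\Lambda$ with $w\eta=w(\gamma-\alpha_0)$ and $2\eta\les\alpha-\alpha_0$ for all $\alpha\in F$ above $\gamma$.
Put $x=\alpha_0+\eta$.
For $\alpha\in F$ below $\gamma$, both $x-\alpha$ and $\gamma-\alpha$ are positive of class $\max\{w\eta,w(\alpha_0-\alpha)\}$.
For $\alpha\in F$ above $\gamma$, both $\alpha-x$ and $\alpha-\gamma$ lie between $(\alpha-\alpha_0)/2$ and $\alpha-\alpha_0$.

This proves quantifier elimination, and completeness follows since $\{0\}$ is a substructure of every model.
One model is the additive group of a real closed field with a proper convex valuation ring, taking $\prec$ for $\lhd$.
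Such valued fields have NIP.
\end{proof}

\begin{thm}\label{thm:qe}
The theory $\Tcl$ is complete and decidable, has NIP, and eliminates quantifiers in $\cL_\ll$.
It is the model completion of the theory of scaled fields.
\end{thm}
\begin{proof}
Let $K$ and $L$ be closed, and let $f\colon E\to L$ be an $\cL_\ll$-embedding of a differential subfield $E$ of $K$.
We show that $f$ is elementary.
Extend $f$ to a valued field embedding of the algebraic closure of $E$.
The extension automatically respects $\partial$ and $\ll$, so we may assume $E$ is algebraically closed.

As $\kk_E^\x$ is divisible, there is a retraction $\pi_E\colon\rv(E^\x)\to\kk_E^\x$.
It agrees with the identity of $\kk^\x$ on $\rv(E^\x)\cap\kk^\x=\kk_E^\x$.
Since $\kk^\x$ is divisible, these two maps have a common extension to a morphism $\pi\colon\RV^\x\to\kk^\x$.
Do the same in $L$, starting from the retraction corresponding to $\pi_E$ under $f$.
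This identifies $\RV^\x$ with $\kk^\x\x\Gamma$ and $\RV_L^\x$ with $\kk_L^\x\x\Gamma_L$, in such a way that $\bar f$ is the product of the induced maps $\kk_E\to\kk_L$ and $\Gamma_E\to\Gamma_L$.
These are elementary, by quantifier elimination for differentially closed fields and by Lemma~\ref{l:scale}.
Because $\Gamma_0=\{0\}$, it follows that $f$ is good, hence elementary by Corollary~\ref{c:elem}.

This proves quantifier elimination, and taking $E=\Q$ gives completeness.
As $\Tcl$ is recursively axiomatized, it is decidable.
It is the model completion by Proposition~\ref{p:closed}.

By quantifier elimination, every formula is equivalent to one of the form $\varphi(x,x',\dots,x^{(r)})$, where $\varphi$ does not involve $\partial$.
So for NIP it suffices to consider the reduct without the derivation.
This is an algebraically closed valued field whose value group is expanded by a dense scale.
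Algebraically closed valued fields have NIP, and their value group is stably embedded as a pure ordered group.
An NIP expansion of the induced structure on a stably embedded set preserves NIP \cite[\S2]{JS}, so Lemma~\ref{l:scale} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ec}]
Call $K$ \emph{standard} if it is closed and $\ll$ is the archimedean scale.
In view of \eqref{eq:small}, condition (3) of the theorem says that
\begin{equation}\label{eq:std}
D_\gamma\ =\ \{a\in K:\ a\prece1\ \text{ or }\ va=o(\gamma)\}\qquad\text{for all }\gamma\neq0.
\end{equation}
This implies that $K$ is full and that $\ll$ is the archimedean scale.
Together with \eqref{eq:D}, it follows that conditions (1)--(3) hold exactly when $K$ is standard.
By Proposition~\ref{p:closed}, every $K$ has a standard extension.

Suppose $K$ is standard, and let $L$ be any extension of $K$.
Enlarging $L$, we may assume it is standard.
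The inclusion $K\subseteq L$ preserves the archimedean scale, so it is elementary by Theorem~\ref{thm:qe}.
Hence $K$ is existentially closed.

Conversely, let $K$ be existentially closed and take a standard extension $L$.
Condition (1) is a $\forall\exists$-property, so it passes from $L$ to $K$.
The sets $D_\gamma$ are existentially definable, so \eqref{eq:std} passes to $K$ as well.
Thus in both fields the archimedean scale is $\ll$, which is given by a fixed existential formula.
For $\alpha,\gamma\in\Gamma$ with $\alpha=o(\gamma)$, the statement that $\alpha\ll\beta\ll\gamma$ for some $\beta$ is therefore existential, and it holds in $L$.
The same is true, for any $\alpha\in\Gamma$, of the statement that $\alpha\ll\beta$ for some $\beta$.
So these statements hold in $K$, which gives (2).

The assertions about the common theory now follow from Theorem~\ref{thm:qe}.
Finally, let $K$ be standard and $\alpha>0$ in $\Gamma$.
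The conditions ``$\gamma>n\alpha$'' for all $n$ and ``not $\alpha\ll\gamma$'' are finitely satisfiable in $\Gamma$.
An elementary extension of $K$ realizing them is not standard, hence not existentially closed.
So the existentially closed fields do not form an elementary class.
As the theory of valued differential fields with small derivation is universal, it has no model companion.
\end{proof}

\begin{cor}\label{cor:alg}
The class of valued differential fields with small derivation has the amalgamation property.
It is decidable whether a finite system of conditions $P=0$, $P\prece Q$, $P\prec Q$, with $P,Q\in\Q\{Y_1,\dots,Y_n\}$, has a solution in some member of this class.
The same holds for solvability in some valued differential field of equicharacteristic $0$ with continuous derivation.
\end{cor}
\begin{proof}
Any two extensions of $K$ are contained in standard fields.
These are elementarily equivalent over $K$ by Theorem~\ref{thm:qe}, so they embed over $K$ into a common closed field.
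A system is solvable in some member of the class if and only if it is solvable in some closed field, and $\Tcl$ is complete and decidable.
For continuous derivations, replace $\partial$ by $\phi\partial$ in the system, where $\phi$ is a new unknown subject to $0\prec\phi$.
\end{proof}

\subsection*{Examples}
We first exhibit an existentially closed Hahn field.

\begin{ex}
Let $\kk$ be countable and linearly surjective.
Let $\Gamma=\bigoplus_{q\in\Q}\R e_q$, ordered so that $0<e_p=o(e_q)$ for $p<q$.
Well-ordered subsets of $\Gamma$ are countable, so $H=\Hahn\Gamma$ has cardinality $2^{\aleph_0}$.
Let $A_q$ be the $\Q$-vector space of all $a\in H^{\les}$ with $a=0$ or $va=o(e_q)$.
Choose a $\Q$-linear surjection $\lambda_q\colon\R\to A_q$ with $\lambda_q(1)=0$; its fibers are dense in $\R$.
Then $\lambda(\sum_qx_qe_q)=\sum_q\lambda_q(x_q)$ is admissible.
Density of the fibers and $(1+\oo_H)^\dagger=\oo_H$ give \eqref{eq:std} in $\Hahn\Gamma_\lambda$.
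So this field is full and d-henselian with $\Gamma_0=\{0\}$.
It is existentially closed if $\kk$ is differentially closed.
\end{ex}

\begin{ex}[Formal WKB series]\label{ex:wkb}
Let $\kk$ be a closed ordered differential field in the sense of Singer \cite{Si}.
Then $\kk$ is real closed and has decidable theory.
It is linearly surjective, $(\kk^\x)^\dagger=\kk$, and each equation $y'=c$ has solutions in every interval.
Let $B=\varepsilon^{-1}\kk[\varepsilon^{-1}]$, ordered by the sign of the leading coefficient, and let $\Gamma=B\x\Z$, ordered lexicographically.
Write $t^{(S,n)}$ as $e^{-S}\varepsilon^n$, and put $\lambda(S,n)=-S'$, differentiating the coefficients of $S$.
Then $\lambda$ is admissible, and $W=\Hahn\Gamma_\lambda$ consists of formal series
$$\sum_Se^{-S}\sum_nc_{S,n}\,\varepsilon^n\qquad(c_{S,n}\in\kk),\qquad\text{with }\ \varepsilon'=0,\quad (e^{-S})'=-S'e^{-S}.$$

Let $\gamma=(S,n)$, where $S$ has degree $d\ges1$ in $\varepsilon^{-1}$.
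Clearly $D_\gamma\subseteq\varepsilon^{-d}\cO$.
Conversely, every element of $\varepsilon^{-d}\cO$ has the form $-S_1'+c^\dagger+\eta$, with $c\in\kk^\x$, $\eta\prec1$, and $S_1\in B$ of degree at most $d$.
We can choose the coefficient of $\varepsilon^{-d}$ in $S_1$ so small that $|S_1|<|S|$.
Hence $D_\gamma=\varepsilon^{-d}\cO$.
It follows that $\Gamma_0=\{0\}\x\Z$ and that $W$ is full.

Now $B\cong\kk(\!(\varepsilon)\!)/\kk[[\varepsilon]]$, so $(\Gamma,\ll)$ is interpretable in the ordered valued field $\kk(\!(\varepsilon)\!)$ without its derivation.
That field is decidable by the classical AKE theorem.
Moreover, $\RV(W)$ is interpretable in the disjoint union of $\kk$ and $(\Gamma,\ll)$.
By Theorem~\ref{thm:ake}, the valued differential field $W$ has decidable theory.
\end{ex}

\begin{ex}[Fullness cannot be dropped]\label{ex:no}
Let $\kk$ be linearly surjective and take $x\in\kk$ with $x'=1$.
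Order $\Gamma=\Z\x\Z$ lexicographically and put $\varepsilon=t^{(0,1)}$.
Let $K_0$ and $K_1$ be the differential Hahn fields on $\Hahn\Gamma$ given by
$$\lambda_0(k,l)=k\varepsilon^{-2},\qquad\lambda_1(k,l)=k(\varepsilon^{-2}+x\varepsilon^{-1}).$$
Both are d-henselian, and $\RV(K_0)=\RV(K_1)$.
They even induce the same map $\rv(g)\mapsto\rv(g^\dagger)$ for $vg\notin\Gamma_0$.
In $K_0$, the element $g=t^{(1,0)}$ satisfies $g^\dagger\succ1$ and $(g^\dagger)'\prece1$.
In $K_1$, $g^\dagger\succ1$ forces $(g^\dagger)'\asymp\varepsilon^{-1}\succ1$.
Thus $K_0\not\equiv K_1$.
\end{ex}

\end{document}
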